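\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theointro}{Theorem}
\newtheorem*{corointro}{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\M{\mathcal{M}}
\def\P{\mathcal{P}}
\def\F{\mathcal{F}}
\def\L{\mathcal{L}}
\def\vt{\vartheta}

\begin{document}

\title[Nonlinear Mahler equations and trees]{Hypertranscendence of solutions of nonlinear Mahler equations, and the enumeration of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The differential nature of the solutions of linear Mahler equations is now known. The equations that count unlabelled trees lie outside that theory: they are nonlinear, and they involve several substitutions $z\mapsto z^k$, often infinitely many. We give hypertranscendence criteria for such equations. We deduce that the generating series of rooted trees, free trees, forests and alkanes satisfy no algebraic differential equation, even with coefficients meromorphic on the unit disc. We settle the same question for trees with any finite or cofinite set of allowed degrees. We also prove that a series and its Euler transform cannot both be differentially algebraic, unless some derivative of the series has only algebraic singularities in the unit disc. In place of a difference Galois group, the proofs use conjugates and derivations over the fields of meromorphic functions on discs of increasing radius.
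\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the algebraic differential equations that the generating series of unlabelled trees might satisfy. The oldest of these series, $T(z)=z+z^2+2z^3+4z^4+9z^5+\cdots$, counts rooted trees. By the work of Cayley \cite{Ca} and P\'olya \cite{Po}, it is characterized by
\begin{equation}\label{polya}
T(z)=z\exp\Big(T(z)+\frac{T(z^2)}{2}+\frac{T(z^3)}{3}+\cdots\Big).
\end{equation}
Like a Mahler equation, \eqref{polya} relates a function to its values at powers of the variable. But it is nonlinear, it mixes multiplicatively independent powers, and it has infinite order. Equations of this kind are basic in the enumeration of recursive structures up to isomorphism; see \cite{BBY,FS}.

For linear Mahler equations, the question of hypertranscendence\footnote{A series is \emph{hypertranscendental} over a differential field if it and all its derivatives are algebraically independent over that field, and \emph{hyperalgebraic} otherwise. Several series are \emph{hyperalgebraically independent} if they and all their derivatives are algebraically independent.} has been answered. Equations of order one were treated by Nishioka \cite{Ni} and Rand\'e \cite{Ra}. Dreyfus, Hardouin and Roques \cite{DHR} used the parametrized Galois theory of \cite{HS} to handle equations with a large Galois group, and Adamczewski, Dreyfus and Hardouin \cite{ADH} then proved that every Laurent series solution is rational or hypertranscendental.

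Much less is known in the nonlinear case. Becker and Bergweiler \cite{BB} determined the hyperalgebraic solutions of $y(z^d)=f(y(z))$ for a rational function $f$, and their theorem covers rooted binary trees. Medvedev, Nguyen and Scanlon \cite{MNS} proved algebraic independence results for polynomial equations of order one. Di Vizio, Fernandes and Mishna \cite{DFM} proved hypertranscendence for complete plane trees, whose equation is linear of order one. The series $T$ is known not to be holonomic \cite{FGS}. To our knowledge its hypertranscendence was open, as was that of the series of free trees; see \cite{Pa} for the general context. By contrast, the series of plane trees is algebraic, and the exponential series of labelled trees is hyperalgebraic.

Let $\M$ be the field of meromorphic functions on the open unit disc. It contains $\C(z)$, the Laurent series solutions of all linear Mahler equations \cite{Ra}, and the Fourier expansions of modular forms. Let $(w_k)_{k\ge1}$ be nonzero complex numbers of at most polynomial growth. Our first result is the following (see Theorem \ref{infinite}).

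\begin{theointro}
Let $\Pi$ be a polynomial and let $y$ be a convergent series such that
\[
y(z)=z\exp\Big(\sum_{k\ge1}w_k\,y(z^k)\Big)-z\,\Pi\big(z,y(z),\dots,y(z^n)\big).
\]
Then either $y$ is holomorphic on the unit disc, or the series $y(z),y(z^2),y(z^3),\dots$ are hyperalgebraically independent over $\M$.
\end{theointro}

\begin{corointro}[Theorem \ref{classical}]
The series $T(z^k)$, $k\ge1$, and all their derivatives are algebraically independent over $\M$. The generating series of unlabelled free trees and of unlabelled forests are hypertranscendental over $\M$.
\end{corointro}

We prove a second criterion, for polynomial equations of finite order (Theorem \ref{finite}). Together, the two criteria give the following classification (Theorem \ref{degrees}).

\begin{theointro}
Let $S\subset\N$ be finite or cofinite, with $0\in S$. Consider the series of unlabelled rooted trees with outdegrees in $S$, and the series of unlabelled free trees with degrees in $S+1$. If $S\subset\{0,1\}$, both are rational. Otherwise, both are hypertranscendental over $\M$.
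\end{theointro}

The case $S=\{0,1,2,3\}$ is that of the alcohols and alkanes counted by Cayley and P\'olya. Our last result needs no functional equation (see Theorem \ref{euler}). It concerns the passage from a class of structures to the class of its finite multisets. We write $\vt=z\,d/dz$.

\begin{theointro}
Suppose that a convergent series $a=\sum_{n\ge1}a(n)z^n$ and its Euler transform $\prod_{n\ge1}(1-z^n)^{-a(n)}$ are both hyperalgebraic over $\M$. Then, for some $m\ge0$, the series $\vt^ma$ is algebraic over the meromorphic functions on every disc $|z|<r<1$. If moreover $a$ is holonomic, then $\vt^ma$ is meromorphic on the unit disc.
\end{theointro}

Jacobi's theta functions show that the meromorphic case does occur with poles inside the disc, and that $m$ cannot always be taken to be $0$ (Remark \ref{sharp}).

Here is the idea of the proofs. If $y$ has radius of convergence $\rho<1$, then $y(z^k)$ has radius of convergence $\rho^{1/k}$. P\'olya used this to obtain asymptotics. We use it to separate the series $y(z^k)$ from each other: over the meromorphic functions on a suitable disc, $y(z^k)$ can be moved while every $y(z^j)$ with $j>k$ stays fixed. The motion is a conjugation in the algebraic case and a derivation in the transcendental case. It preserves all differential relations. We arrange that its effect on $y$ is nonzero but vanishes to a very high order at $0$, and a differential equation does not allow this. The last point goes back to Hurwitz \cite{Hu}; see also \cite{DL}. Our use of derivations commuting with $\vt$ is in the spirit of Ax \cite{Ax}.

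We do not obtain a classification for all nonlinear Mahler equations. Our method needs a singularity inside the unit disc. It says nothing about solutions in $\M$, among which are hyperalgebraic transcendental functions such as the modular invariant. Other limits are listed in Remark \ref{limits}.

Section \ref{s1} collects facts on the operators $z\mapsto z^k$. Section \ref{s2} gives general consequences of hyperalgebraicity. The three main theorems are proved in Section \ref{s3}, and they are applied to trees in Section \ref{s4}.

\medskip
\noindent\textbf{General conventions.} We let $\P$ be the field of formal Puiseux series over $\C$, and $v$ its valuation. The symbol $o(1)$ stands for an element of $\P$ of positive valuation, and $\C\{z\}$ is the ring of convergent series. Differential fields are always taken with respect to $\vt$. For $k\ge1$ we write $f_k=\phi_k(f)=f(z^k)$, so that $\vt\phi_k=k\phi_k\vt$. The sequence $(w_k)$ is as above.

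\section{Mahler operators and meromorphic functions}\label{s1}

\subsection{Meromorphic functions on discs}

For $0<r\le1$, let $\M_r\subset\C((z))$ be the differential field of meromorphic functions on $|z|<r$. These fields decrease as $r$ increases, and $\M_1=\M$.

\begin{lem}\label{degree}
Let $f\in\C((z))$. The degree of $f_k$ over $\M_r$, finite or infinite, equals the degree of $f$ over $\M_{r^k}$.
\end{lem}

\begin{proof}
Averaging over the $k$-th roots of unity gives $\M_r=\bigoplus_{i=0}^{k-1}z^i\phi_k(\M_{r^k})$. Write $Q\in\M_r[Y]$ accordingly as $\sum_i z^i\phi_k(Q_i)$. By separating exponents modulo $k$, we see that $Q(f_k)=0$ if and only if $Q_i(f)=0$ for all $i$.
\end{proof}

\subsection{Action on formal solutions}

Let $\F$ be the $\P$-algebra generated by the symbols $\ell=\log z$, $z^\alpha$ with $\alpha\in\C$, and $e^Q$, where $Q$ is a finite linear combination of negative rational powers of $z$. The usual rules of multiplication and derivation apply. We use the following facts \cite[\S3.2]{vdPS}. The ring $\F$ is an integral domain, and the constants of its fraction field are $\C$. Every system $\vt Y=AY$ with $A\in\P^{d\times d}$ has a solution in $\mathrm{GL}_d(\F)$.

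An element of $\F$ has a unique expansion $\sum e^Qz^\alpha p_{Q,\alpha}(\ell)$ with $p_{Q,\alpha}\in\C[\ell]$. Finitely many $Q$ occur in it, and the exponents $\alpha$ that occur form a closed discrete subset of $\C$. The substitution $\phi_k$ extends to an automorphism of $\F$. Thus $\F$ is a module over
\[
\Lambda=\bigoplus_{k\ge1}\C\phi_k,
\]
which is the polynomial ring in the $\phi_p$, $p$ prime.

\begin{lem}\label{torsion}
The $\Lambda$-module $\F/\C[\ell]$ is torsion-free.
\end{lem}

\begin{proof}
Let $u\notin\C[\ell]$ and $\lambda=\sum c_k\phi_k\ne0$. Suppose first that some $Q\ne0$ occurs in $u$. Choose $Q$ of maximal degree in $1/z$, and take $k$ maximal with $c_k\neq0$. The terms in $e^{Q(z^k)}$ of $c_k\phi_k(u)$ cannot cancel in $\lambda u$.

Otherwise, choose an exponent $\alpha\ne0$ of $u$ such that no exponent of $u$ lies on the open segment from $0$ to $\alpha$. Take $k$ minimal with $c_k\ne0$. The term in $z^{k\alpha}$ of $c_k\phi_k(u)$ cannot cancel. In both cases $\lambda u\notin\C[\ell]$.
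\end{proof}

\begin{propo}\label{primes}
Let $V\subset\F$ be a finite-dimensional $\C$-vector space with $V\cap\C[\ell]=0$. There exists $q_0$ with the following property. If $q>q_0$ is prime and $J_1,\dots,J_q\in V$ satisfy $\sum_{k\le q}\phi_k(J_k)=0$, then $J_q=0$.
\end{propo}

\begin{proof}
A basis of $V$ defines a $\Lambda$-linear map $\Lambda^d\to\F/\C[\ell]$. Let $\mathcal R$ be its kernel. By Lemma \ref{torsion}, $\mathcal R$ is the intersection of $\Lambda^d$ with a subspace of $\operatorname{Frac}(\Lambda)^d$. So $\mathcal R$ is the common kernel of finitely many linear forms with coefficients in $\Lambda$. These coefficients involve only the variables $\phi_p$ with $p\le q_0$, for some $q_0$.

If $q>q_0$ and an element of $\mathcal R$ is expanded in powers of $\phi_q$, then every coefficient belongs to $\mathcal R$. For the relation in the statement, the coefficient of $\phi_q$ is the coordinate vector of $J_q$. Hence $J_q\in V\cap\C[\ell]=0$.
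\end{proof}

\section{Consequences of hyperalgebraicity}\label{s2}

\subsection{Linearization}

Let $f\in\P$ be hyperalgebraic over $\M$. Choose a nonzero differential polynomial $P\in\M[Y,\vt Y,\dots]$ of minimal total degree such that $P(f)=0$. By minimality, the nonzero partial derivatives of $P$ do not vanish at $f$. Hence the operator
\[
\L=\sum_{j}\frac{\partial P}{\partial(\vt^jY)}(f)\,\vt^j
\]
is nonzero. Let $V(f)$ be its kernel in $\F$. This is a finite-dimensional $\C$-vector space.

Let $F$ be a differential field with $\M\subset F\subset\P$. We call a derivation $\partial:F\to\F$ \emph{admissible} if it vanishes on $\M$ and commutes with $\vt$.

\begin{lem}\label{jacobi}
If $\partial:F\to\F$ is admissible and $f_k\in F$, then $\partial f_k\in\phi_k(V(f))$.
\end{lem}

\begin{proof}
The series $f_k$ is a zero of the differential polynomial obtained from $P$ by applying $\phi_k$ to the coefficients and replacing $\vt$ by $\vt/k$. Its coefficients lie in $\M$. Applying $\partial$ to this relation gives $\phi_k\L\phi_k^{-1}(\partial f_k)=0$.
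\end{proof}

\begin{lem}\label{exist}
Let $\M\subset B\subset F\subset\P$ be differential fields, with $F$ of finite transcendence degree over $B$. If $x\in F$ is transcendental over $B$, there is an admissible derivation $\partial:F\to\F$ that vanishes on $B$ and satisfies $\partial x\ne0$.
\end{lem}

\begin{proof}
Extend $x=x^{(1)}$ to a transcendence basis $x^{(1)},\dots,x^{(d)}$. A $B$-derivation $\partial:F\to\F$ is given by an arbitrary vector $(\partial x^{(i)})\in\F^d$. The commutator $[\partial,\vt]$ is again a $B$-derivation. It vanishes if and only if
\[
\vt(\partial x^{(i)})=\sum_j\frac{\partial(\vt x^{(i)})}{\partial x^{(j)}}\,\partial x^{(j)}\qquad(1\le i\le d).
\]
This linear system has a solution in $\mathrm{GL}_d(\F)$, and some column of that matrix has a nonzero first entry.
\end{proof}

\subsection{Families of solutions}

The next lemma is the classical finite determinacy property \cite{Hu,DL}. We keep the notation $f$, $P$, $\L$.

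\begin{lem}\label{hurwitz}
There exists $N$ such that $P(f+h)\ne0$ for every nonzero $h\in\P$ with $v(h)>N$.
\end{lem}

\begin{proof}
Let $z^\nu I(\vt)$ be the part of lowest valuation of $\L$, where $I$ is a nonzero polynomial. If $v(h)$ is large, it is not a root of $I$, so $v(\L h)=\nu+v(h)$. On the other hand $v(P(f+h)-\L h)\ge2v(h)-C$, for a constant $C$.
\end{proof}

\begin{lem}\label{cube}
Let $g^{(1)},g^{(2)},\dots\in\P$ be linearly independent over $\C$. Then $P(f+\sum_{i\in I}g^{(i)})\neq0$ for some finite set $I$.
\end{lem}

\begin{proof}
Suppose not. Let $d$ be the degree of $P$, and let $\widetilde P$ be the polarization of its part of degree $d$. This is a nonzero $d$-linear differential polynomial. Taking $d$-fold differences shows that $\widetilde P(g^{(i_1)},\dots,g^{(i_d)})=0$ whenever the indices are distinct.

Fix $i_1,\dots,i_{d-1}$. We obtain a linear operator in the last variable with an infinite-dimensional kernel, so all its coefficients vanish. These coefficients are $(d-1)$-linear differential polynomials in $g^{(i_1)},\dots,g^{(i_{d-1})}$. By induction on $d$ we get $\widetilde P=0$, a contradiction.
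\end{proof}

\section{Hypertranscendence of solutions of nonlinear Mahler equations}\label{s3}

\subsection{Equations of infinite order}

Let $\Pi\in\C[z,Y_1,\dots,Y_n]$, and let $y\in z\C\{z\}$ be a solution of
\begin{equation}\label{eqinf}
y=z\exp\Big(\sum_{k\ge1}w_ky_k\Big)-z\,\Pi(z,y_1,\dots,y_n).
\end{equation}

\begin{theo}\label{infinite}
If the radius of convergence $\rho$ of $y$ is less than $1$, then $y_1,y_2,y_3,\dots$ are hyperalgebraically independent over $\M$.
\end{theo}

We assume $\rho<1$ throughout this subsection. The proof rests on two preliminary results.

\begin{lem}\label{transc}
The series $y$ is transcendental over $\M_r$ for every $r>\rho$.
\end{lem}

\begin{proof}
We may assume $r\le\sqrt\rho$. Then $y_2,\dots,y_n$ and $H=\sum_{k\ge2}w_ky_k$ are holomorphic on $|z|<r$.

Suppose that $y$ has finite degree $d$ over $\M_r$. By \cite[Theorem 8.9]{Fo}, there are a connected Riemann surface $X$, a $d$-sheeted branched covering $z$ from $X$ to the disc, and a meromorphic function $\eta$ on $X$ whose branches are the $d$ conjugates of $y$. By analytic continuation, the identity
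\[
\eta=z\,e^{w_1\eta+H}-z\,\Pi(z,\eta,y_2,\dots,y_n)
\]
holds on $X$ away from the poles of $\eta$. At a pole, the exponential would have an essential singularity while all the other terms are meromorphic. So $\eta$ has no pole.

The identity now shows that $\eta$ vanishes at every point above $z=0$. By the uniqueness part of the implicit function theorem, $\eta=y(z)$ near each such point. Hence $d=1$, and $y$ is holomorphic on $|z|<r$. This contradicts $r>\rho$.
\end{proof}

For $K\ge1$, put
\[
B_K=\M_{\rho^{1/(K+1)}},\qquad F_K=B_K(y_1,\dots,y_K).
\]
Note that $y_j\in B_K$ for all $j>K$.

\begin{propo}\label{deriv}
The field $F_K$ is stable under $\vt$. It has an admissible derivation $\partial:F_K\to F_K$, vanishing on $B_K$, such that:
\begin{enumerate}
\item $\partial y_k=0$ unless $k$ divides $K$;
\item $v(\partial y_K)=K$;
\item if $K=iq$ with $q>n$ prime, then $v(\partial y_i)=i+K$.
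\end{enumerate}
\end{propo}

\begin{proof}
By Lemmas \ref{degree} and \ref{transc}, $y_k$ is transcendental over $B_k$. For $k\le K$, the field $B_k$ contains $B_K(y_{k+1},\dots,y_K)$. So $y_1,\dots,y_K$ are algebraically independent over $B_K$.

For $k\le K$, put $U_k=z^{-k}y_k+\Pi(z^k,y_k,\dots,y_{nk})\in F_K$. Equation \eqref{eqinf} says that $U_k=\exp(\sum_l w_ly_{kl})$. In particular $U_k=1+o(1)$, and
\begin{equation}\label{logder}
\frac{\vt U_k}{U_k}-\sum_{l\le K/k}w_l\,\vt y_{kl}=\beta_k,\qquad\text{where }\beta_k=\sum_{l>K/k}w_l\,\vt y_{kl}\in B_K .
\end{equation}
The coefficient of $\vt y_k$ on the left is
\[
\lambda_k=\Big(z^{-k}+\frac{\partial\Pi}{\partial Y_1}(z^k,y_k,\dots,y_{nk})\Big)U_k^{-1}-w_1,
\]
which has valuation $-k$. Descending induction on $k$ shows that $\vt y_k\in F_K$.

For a $B_K$-derivation $\partial$ of $F_K$ and $k\le K$, put
\[
\omega_k(\partial)=\frac{\partial U_k}{U_k}-\sum_{l\le K/k}w_l\,\partial y_{kl}.
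\]
This equals $\lambda_k\partial y_k$ plus a linear combination of the $\partial y_{kl}$ with $l\ge2$. So a $B_K$-derivation is determined by the values of $\omega_1,\dots,\omega_K$, and these values can be prescribed freely. Define $\partial$ by $\omega_K(\partial)=1$ and $\omega_k(\partial)=0$ for $k<K$. By \eqref{logder},
\[
\omega_k([\partial,\vt])=\partial\beta_k-\vt(\omega_k(\partial))=0\qquad(k\le K).
\]
Hence $[\partial,\vt]=0$, and $\partial$ is admissible.

If $k$ does not divide $K$, then no multiple of $k$ does. So (1) follows by descending induction. Next, $\partial y_K=1/\lambda_K$, which gives (2). In case (3), the only multiples of $i$ that divide $K$ are $i$ and $K$. Since $q>n$, the expression of $U_i$ does not involve $y_K$. So $\omega_i(\partial)=0$ reads $\lambda_i\partial y_i=w_q\partial y_K$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
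Suppose that $P(y_1,\dots,y_s)=0$ for a nonzero differential polynomial $P$ over $\M$, chosen of minimal total degree. As in Section \ref{s2}, the operators
\[
\L_j=\sum_{r}\frac{\partial P}{\partial(\vt^rY_j)}(y_1,\dots,y_s)\,\vt^r\qquad(1\le j\le s)
\]
are not all zero. Let $i$ be the smallest index with $\L_i\ne0$.

Let $q>\max(n,s)$ be prime, and let $\partial$ be the derivation given by Proposition \ref{deriv} for $K=iq$. Then $\sum_j\L_j(\partial y_j)=0$. If $i<j\le s$, then $j$ does not divide $iq$, so $\partial y_j=0$. Therefore $\L_i(\partial y_i)=0$.

Thus the nonzero operator $\L_i$ has a solution of valuation $i(q+1)$ for every large prime $q$. These solutions are linearly independent over $\C$, which is impossible.
\end{proof}

\subsection{Equations of finite order}

Let $D\ge2$ and $R\in\C[z,Y_1,\dots,Y_D]$. Let $y\in z\C\{z\}$ be a solution of
\begin{equation}\label{eqfin}
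y=z\,R(z,y_1,\dots,y_D).
\end{equation}
We give $Y_k$ the weight $k$, and $z$ the weight $0$. The following assumption is in force in this subsection.

\begin{hyp}\label{H}
Every monomial of $R$ has weight at most $D$. The coefficient $\kappa$ of $Y_1^D$ is a nonzero constant. The radius of convergence $\rho$ of $y$ is less than $1$.
\end{hyp}

\begin{theo}\label{finite}
Suppose that there is a prime $q$ with $D/2<q<D$ such that
\[
R_q:=\frac{\partial R}{\partial Y_q}(z,y_1,\dots,y_D)\neq0 .
\]
Then $y$ is hypertranscendental over $\M$.
\end{theo}

The series $y$ is now algebraic over the field generated by $z,y_2,\dots,y_D$, so we use conjugates instead of derivations. Consider
\[
Q(Y)=zR(z,Y,y_2,\dots,y_D)-Y.
\]
Its leading coefficient is $\kappa z$, the coefficient of $Y$ is $-1+o(1)$, and the other coefficients are divisible by $z$. By its Newton polygon, $Q=(Y-y)Q_\infty$, where $Q_\infty$ has the $D-1$ roots
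\begin{equation}\label{large}
c\,z^{-1/(D-1)}(1+o(1)),\qquad \kappa c^{D-1}=1 .
\end{equation}
In particular, $Q_\infty$ is irreducible over $\C((z))$.

Call a sequence $(\eta^{(k)})_{k\ge1}$ in $\P$ a \emph{modification} of $(y_k)$ if $\eta^{(k)}=y_k$ for all large $k$, and
\[
\eta^{(k)}=z^kR\big(z^k,\eta^{(k)},\eta^{(2k)},\dots,\eta^{(Dk)}\big)\qquad\text{for all }k\ge1.
\]

\begin{propo}\label{conj}
Every modification of $(y_k)$ satisfies all the algebraic differential relations over $\M$ that $(y_k)$ satisfies.
\end{propo}

\begin{proof}
Let $\rho<r\le\sqrt\rho$. The coefficients of $Q$ are holomorphic on $|z|<r$, and the leading one vanishes only at $0$. If $y$ belonged to $\M_r$, it would therefore have no pole in $|z|<r$, contrary to $r>\rho$. The only factorization of $Q$ over $\C((z))$ is $(Y-y)Q_\infty$. So $Q$ is irreducible over $\M_r$. By Lemma \ref{degree}, $y_k$ has degree $D$ over $B_k=\M_{\rho^{1/(k+1)}}$.

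Choose $K$ with $\eta^{(k)}=y_k$ for $k>K$. For $k\le K$, the field $B_K(y_{k+1},\dots,y_K)$ is contained in $B_k$. So $\phi_k(Q)$ is irreducible over that field. Descending induction on $k$ now gives a $B_K$-embedding of $B_K(y_1,\dots,y_K)$ into $\P$ that sends each $y_k$ to $\eta^{(k)}$. It commutes with $\vt$, because a derivation extends uniquely to an algebraic extension.
\end{proof}

\begin{lem}\label{small}
Under the hypothesis of Theorem \ref{finite}, there are nonzero $h^{(0)},h^{(1)},\dots\in\P$ with the following properties.
\begin{enumerate}
\item We have $v(h^{(j)})\to\infty$, and $h^{(j+1)}=(1+o(1))\,zR_q\,h^{(j)}(z^q)$ for $j\ge1$.
\item For every $m$, we obtain a modification of $(y_k)$ by adding $h^{(m-i)}(z^{q^i})$ to $y_{q^i}$ for $0\le i\le m$, and leaving the other terms unchanged.
\end{enumerate}
\end{lem}

\begin{proof}
Since $2q>D$, we have $R=R'+R''Y_q$, where $R'$ and $R''$ do not involve $Y_q$, and $R''$ has weight at most $D-q$. Write $R[u,u']$ for the value of $R$ at $Y_1=u$, $Y_q=u'$ and $Y_l=y_l$ for $l\ne1,q$. We construct $u^{(0)},u^{(1)},\ldots\in\P$ such that $u^{(0)}$ is one of the roots \eqref{large} and
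\begin{equation}\label{step}
u^{(j+1)}=zR\big[u^{(j+1)},u^{(j)}(z^q)\big].
\end{equation}

Take $j=0$. The series $z\,u^{(0)}(z^q)$ has valuation $1-q/(D-1)\ge0$. So \eqref{step} is a polynomial equation for $u=u^{(1)}$ whose coefficients have nonnegative valuation. If $q<D-1$, its reduction is $u=0$. If $q=D-1$, then $R''=\alpha(z)+\gamma(z)Y_1$, and the reduction is $u=c(\alpha(0)+\gamma(0)u)$. There are $D-1\ge2$ choices for $c$ in \eqref{large}, and we take one with $c\gamma(0)\ne1$. In both cases, Hensel's lemma gives a root with $v(u^{(1)})\ge0$.

For $j\ge1$ we have $v(u^{(j)})\ge0$ by induction. The reduction of \eqref{step} is then $u=0$, and there is a root $u^{(j+1)}$ of positive valuation.

Put $h^{(j)}=u^{(j)}-y$. Subtracting \eqref{eqfin} from \eqref{step} gives
\[
h^{(j+1)}(1-z\Delta_j)=zR_q\,h^{(j)}(z^q),
\]
where $\Delta_j$ is a divided difference of $R$ in $Y_1$. Since $h^{(0)}\ne0$, no $h^{(j)}$ is zero. For $j\ge1$ we have $v(\Delta_j)\ge0$, and this gives (1).

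For (2), note that $q^2>D$. So the equation of index $q^i$ involves no modified term other than those of indices $q^i$ and $q^{i+1}$. It holds by \eqref{step} for $i<m$, and because $Q(u^{(0)})=0$ for $i=m$. The other equations involve no modified term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose that $y$ is hyperalgebraic over $\M$, and let $P$ be as in Section \ref{s2}. By Proposition \ref{conj} and Lemma \ref{small}, $P(y+h^{(m)})=0$ for all $m$. This contradicts Lemma \ref{hurwitz}.
\end{proof}

\subsection{The Euler transform}

The logarithm of the Euler transform of $a$ is $\sum_k a(z^k)/k$. So the third theorem of the introduction is the case $w_k=1/k$ of the following one.

\begin{theo}\label{euler}
Let $a\in z\C\{z\}$ and $A=\sum_{k\ge1}w_ka(z^k)$. Suppose that $a$ and $A$ are hyperalgebraic over $\M$.
\begin{enumerate}
\item There exists $m\ge0$ such that $\vt^ma$ is algebraic over $\M_r$ for every $r<1$.
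\item If $a$ satisfies a nonzero linear differential equation over $\C(z)$, then $\vt^ma\in\M$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose $m$ such that $\vt^m$ annihilates the finite-dimensional space $V(a)\cap\C[\ell]$. Put $V=\vt^mV(a)$. If $J\in\F$ and $\vt^mJ\in\C[\ell]$, then $J\in\C[\ell]$. Hence $V\cap\C[\ell]=0$. Put $b=\vt^ma$ and $c_k=k^mw_k$, so that $\vt^mA=\sum c_kb_k$.

(1) Let $\rho>0$ be the supremum of the $r\le1$ such that $b$ is algebraic over $\M_r$, and suppose that $\rho<1$. Let $q$ be a prime, and choose $r$ with $\rho^{1/q}<r<\rho^{1/(q+1)}$. By Lemma \ref{degree}, $b_q$ is transcendental over $\M_r$, and $b_k$ is algebraic over $\M_r$ for $k>q$.

Choose $N\ge q$ such that $\sum_{k>N}w_ka_k\in\M_r$. The differential field $F$ generated by $a_1,\dots,a_N$ over $\M_r$ contains $A$ and has finite transcendence degree over $\M_r$. Lemma \ref{exist} gives an admissible derivation $\partial$ of $F$ that vanishes on $\M_r$ and satisfies $\partial b_q\ne0$. It annihilates every element algebraic over $\M_r$, so
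\[
\vt^m\partial A=\sum_{k\le q}c_k\,\partial b_k .
\]
By Lemma \ref{jacobi}, the left side lies in $W=\vt^mV(A)$, and $\partial b_k\in\phi_k(V)$.

So for every prime $q$, the finite-dimensional space $W$ contains an element $\sum_{k\le q}\phi_k(J_k)$ with $J_k\in V$ and $J_q\ne0$. Take $\dim W+1$ primes larger than the integer $q_0$ of Proposition \ref{primes}. The corresponding elements of $W$ are linearly dependent. The largest prime that occurs in a dependence relation contradicts Proposition \ref{primes}.

(2) Let $\Sigma$ be the finite set of nonzero singular points of a linear differential equation for $b$. Suppose that $b\notin\M$, and let now $\rho<1$ be the largest number with $b\in\M_\rho$. By (1), $b$ has an algebraic branch point $\xi\in\Sigma$ with $|\xi|=\rho$.

We regard convergent Puiseux series as germs on the positive real axis near $0$. Fix a path that starts along this axis and goes to $\xi$ inside $\{0<|z|<\rho\}\setminus\Sigma$. Let $\gamma$ be the loop that follows this path, turns once around $\xi$, and comes back. Continuation along $\gamma$ changes $b$ into $b+g$, with $g\in\P$ nonzero. Moreover $g$ is not constant, since $b$ has finitely many branches over a slightly larger disc.

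For a prime $q$, let $\gamma_q$ be the lift of $\gamma$ under $z\mapsto z^q$ that starts on the positive axis. It turns around a point $\xi_q$ with $\xi_q^q=\xi$. Deform it slightly so that it avoids the points with $z^k\in\Sigma$, $k<q$. If $q$ is large, then $\xi_q^k\notin\Sigma$ for $1\le k<q$. Indeed $|\xi_q^k|=\rho^{k/q}$, and only finitely many exponents $k/q$ give the modulus of a point of $\Sigma$. We take the turn around $\xi_q$ small enough.

Continuation along $\gamma_q$ then fixes $b_k$ for $k<q$. It also fixes $\sum_{k>q}c_kb_k$, which is meromorphic on $|z|<\rho^{1/(q+1)}$. So it changes $\vt^mA$ into $\vt^mA+c_qg_q$.

If $q'$ is large compared with $q$, the image of $\gamma_q$ under $z\mapsto z^{q'}$ is null-homotopic in a punctured disc disjoint from $\Sigma$. Hence $\gamma_q$ fixes $g_{q'}$. Choose an infinite set $E$ of large primes that is sparse enough for this to hold for all $q<q'$ in $E$. For a finite set $I\subset E$, follow the loops $\gamma_q$, $q\in I$, by decreasing $q$. This changes $\vt^mA$ into $\vt^mA+\sum_{q\in I}c_qg_q$.

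All these series satisfy every differential equation over $\M$ that $\vt^mA$ satisfies. The $g_q$ are linearly independent by Lemma \ref{torsion}. This contradicts Lemma \ref{cube}.
\end{proof}

For instance, the Euler transform of the series of Catalan numbers is hypertranscendental. So is that of any algebraic series with a branch point on a circle of convergence of radius less than $1$.

\begin{rem}\label{sharp}
Let $|x|>1$ and $a=\sum_{n\ge1}(x^n+x^{-n})z^n/n^s$. This is a holonomic series with radius of convergence less than $1$. The logarithmic derivative of its Euler transform is $\sum_k(\vt a)(z^k)$.

For $s=0$, this sum is the Weierstrass function of the curve $\C^\times/z^{\mathbb Z}$ at the point $x$, up to a constant and a multiple of the Eisenstein series $E_2$. For $s=2$ it is $-\log\prod_k(1-xz^k)(1-x^{-1}z^k)$. Both are classically hyperalgebraic in $z$. So poles must be allowed in Theorem \ref{euler}, even for positive integer coefficients (take $s=0$ and $x+x^{-1}=3$). The case $s=2$ shows that one cannot always take $m=0$.
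\end{rem}

\section{Applications}\label{s4}

\subsection{The equations of P\'olya and Otter}

Let $Z_d(Y_1,\dots,Y_d)$ be the cycle index of the symmetric group on $d$ letters, with $Z_d=0$ for $d<0$. Thus
\[
\sum_{d\ge0}Z_dX^d=\exp\Big(\sum_{k\ge1}\frac{Y_kX^k}{k}\Big),\qquad\frac{\partial Z_d}{\partial Y_k}=\frac{Z_{d-k}}{k}.
\]
Let $S\subset\N$ contain $0$. Let $y$ count, by vertices, the unlabelled rooted trees whose outdegrees all lie in $S$. Let $t$ count the unlabelled free trees whose degrees all lie in $S+1$. The formulas of P\'olya and Otter \cite{Po,Ot} (see also \cite{FS}) are
\begin{align}
y&=z\sum_{d\in S}Z_d(y_1,\dots,y_d),\label{yS}\\
t&=z\sum_{d\in S}Z_{d+1}(y_1,\dots,y_{d+1})-\frac{y_1^2-y_2}{2}.\label{tS}
\end{align}

Suppose that $S$ contains some $d\ge2$. Then the radius of convergence of $y$ satisfies $0<\rho<1$. The lower bound follows by comparison with plane trees. For the upper bound, \eqref{yS} gives $y(x)^{d-1}\le d!/x$ on $(0,\rho)$. If $\rho\ge1$, the sum of the coefficients of $y$ would be finite, whereas there are infinitely many trees.

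\subsection{Rooted trees, free trees and forests}

Let $T$ be as in \eqref{polya}. The series of all free trees is $\tau=T-(T^2-T_2)/2$, and that of forests is $f=\exp(\sum_k\tau_k/k)$.

\begin{theo}\label{classical}
The series $T_k$, $k\ge1$, are hyperalgebraically independent over $\M$. The series $\tau$ and $f$ are hypertranscendental over $\M$.
\end{theo}

\begin{proof}
The first assertion is Theorem \ref{infinite} with $w_k=1/k$ and $\Pi=0$. The assertion on $\tau$ follows, because $\tau$ is a nonconstant polynomial in $T_1$ and $T_2$.

For $f$, let $q$ be an odd prime and apply Proposition \ref{deriv} with $K=q$ and $n=1$. The series $g=\vt f/f=\sum_k\vt\tau_k/k$ lies in $F_q$, and
\[
\partial g=\vt\Big((1-T)\,\partial T+\frac1q(1-T_q)\,\partial T_q\Big).
\]
Since $v(\partial T)=q+1$ and $v(\partial T_q)=q$, we get $v(\partial g)=q$. As $q$ varies, these series are linearly independent. By Lemma \ref{jacobi}, $g$ is hypertranscendental, and therefore so is $f$.
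\end{proof}

Theorem \ref{infinite} applies in the same way to rooted trees with no nontrivial automorphism. For them $w_k=(-1)^{k-1}/k$, $\Pi=0$ and $\rho=0.397\ldots$ \cite{HRS}.

\subsection{Trees with restricted degrees}

\begin{theo}\label{degrees}
Let $S$ be finite or cofinite, with $0\in S$. If $S\subset\{0,1\}$, then $y$ and $t$ are rational. Otherwise, $y$ and $t$ are hypertranscendental over $\M$.
\end{theo}

We need the following result for binary trees.

\begin{theo}[Becker and Bergweiler \cite{BB}]\label{BB}
Let $F$ be a polynomial of degree $d\ge2$, and let $\beta$ be a Laurent series with a simple pole such that $\beta(z^d)=F(\beta(z))$. If $\beta$ is hyperalgebraic over $\C(z)$, then $F$ is affinely conjugate to $X^d$ or to plus or minus a Chebyshev polynomial.
\end{theo}

\begin{proof}[Proof of Theorem \ref{degrees}]
If $S\subset\{0,1\}$, the trees are paths and the assertion is clear. We distinguish three other cases.

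\medskip
\noindent\emph{Case 1: $S$ is cofinite.}
Equation \eqref{yS} is \eqref{eqinf} with $w_k=1/k$ and $\Pi=\sum_{d\notin S}Z_d$. By Theorem \ref{infinite}, the $y_k$ are hyperalgebraically independent over $\M$. Using \eqref{yS} to eliminate the exponential from \eqref{tS}, we find
\[
t=y_1-\frac{y_1^2-y_2}{2}-z+z\sum_{d\notin S}(Z_d-Z_{d+1})(y_1,y_2,\dots).
\]
This is a nonconstant polynomial in the $y_k$, so $t$ is hypertranscendental too.

\medskip
\noindent\emph{Case 2: $S$ is finite and $D=\max S\ge3$.}
Assumption \ref{H} holds for $R=\sum_{d\in S}Z_d$. Bertrand's postulate gives a prime $q$ with $D/2<q<D$. The series $R_q=q^{-1}\sum_{d\in S}Z_{d-q}(y_1,y_2,\dots)$ is nonzero and has nonnegative coefficients. By Theorem \ref{finite}, $y$ is hypertranscendental.

Write \eqref{tS} as $t=G(z,y_1,\dots,y_{D+1})$. Let $G_k$ be the value of $\partial G/\partial Y_k$ at this point, with $G_k=0$ for $k>D+1$. By \eqref{yS}, $G_1=0$. For $k\ge2$ the series $G_k$ has nonnegative coefficients, and $G_q\ne0$.

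Let $t^{(m)}$ be the value of $G$ on the $m$-th modification of Lemma \ref{small}, with $m\ge3$. Put $\varepsilon=h^{(m-2)}(z^{q^2})$. Since $q^3>D+1$, only the modified terms of indices $1$, $q$ and $q^2$ can occur in $G$. By Lemma \ref{small}(1) and Taylor's formula,
\[
t^{(m)}-t=\varepsilon\Big((1+o(1))\,z^q\phi_q(R_q)\,G_q+G_{q^2}\Big)+\varepsilon^2u,\qquad v(u)\ge0 .
\]
By positivity, the factor in large parentheses is nonzero and its valuation does not depend on $m$. Also $v(\varepsilon)\to\infty$. So $t^{(m)}\ne t$ for large $m$, and $v(t^{(m)}-t)\to\infty$. By Proposition \ref{conj}, $t^{(m)}$ satisfies every differential equation over $\M$ that $t$ satisfies. By Lemma \ref{hurwitz}, $t$ is hypertranscendental.

\medskip
\noindent\emph{Case 3: $\max S=2$.}
Here $y=z\big(1+ey+(y^2+y_2)/2\big)$ with $e\in\{0,1\}$, and Assumption \ref{H} holds with $D=2$. The series $u=z^{-1}-e-y$ satisfies $u_2=u^2+2z^{-e}$. It follows that
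\[
u=z^{-e/2}\beta(z^{1-e/2}),\qquad\text{where }\beta(z^2)=\beta(z)^2+2,\quad\beta=z^{-1}+\cdots .
\]
The polynomial $X^2+2$ has an unbounded critical orbit, so $\beta$ is hypertranscendental by Theorem \ref{BB}.

Fix $j\in\{1,3\}$, and put $x=z^{j(1-e/2)}$. Let $\zeta$ be a root of unity whose order is a power of $2$. For $k=2^ij$, $i\ge0$, replace $u_k=z^{-ek/2}\beta(x^{2^i})$ by $z^{-ek/2}\beta((\zeta x)^{2^i})$. This defines a modification of $(y_k)$.

For $j=1$, it changes $y$ into an affine function of $\beta(\zeta x)$. For $j=3$, it fixes $y_1$ and $y_2$. Since $t-zy_3/3$ is a polynomial in $z,y_1,y_2$, it then changes $t$ into an affine function of $\beta(\zeta x)$. In both cases the affine function is nonconstant, has coefficients in $\P$, and does not depend on $\zeta$. By Proposition \ref{conj}, if $y$ or $t$ were hyperalgebraic over $\M$, some nonzero differential polynomial $P$ over $\P$ would vanish at all the series $\beta(\zeta x)$.

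Write $P=\sum_\alpha x^\alpha P_\alpha$, where $P_\alpha$ is a differential polynomial in $x\,d/dx$ with constant coefficients, and write $P_\alpha(\beta(x))=\sum_np_{\alpha,n}x^n$. The indices $\alpha$ and $n$ are bounded below, and
\[
0=P(\beta(\zeta x))=\sum_{\alpha,n}p_{\alpha,n}\,\zeta^n x^{\alpha+n}.
\]
The coefficient of each power of $x$ is a Laurent polynomial in $\zeta$ with infinitely many roots. So all the $p_{\alpha,n}$ vanish, that is, $P_\alpha(\beta)=0$ for every $\alpha$. Since $\beta$ is hypertranscendental, $P=0$. This is a contradiction.
\end{proof}

Taking $S=\{0,1,2,3\}$, we see that the series of alkanes is hypertranscendental. Taking $S=\N\setminus\{1\}$ gives the same conclusion for trees with no vertex of degree two.

\begin{rem}\label{limits}
We have not treated systems with several unknown series, nor degree sets that are neither finite nor cofinite. The factor $z$ on the right of \eqref{eqinf} is used in Lemma \ref{transc}. For this reason the equation $2y=z-1+\exp(\sum_ky_k/k)$ of series-parallel networks is not covered. We expect that Theorem \ref{euler}(2) holds without the assumption that $a$ is holonomic. This would settle that example as well, but we have not proved it.
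\end{rem}

\begin{thebibliography}{vdPS03}

\bibitem[ADH21]{ADH} B. Adamczewski, T. Dreyfus and C. Hardouin, \emph{Hypertranscendence and linear difference equations}, J. Amer. Math. Soc. 34 (2021), 475--503.

\bibitem[Ax71]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem[BB95]{BB} P.-G. Becker and W. Bergweiler, \emph{Hypertranscendency of conjugacies in complex dynamics}, Math. Ann. 301 (1995), 463--468.

\bibitem[BBY06]{BBY} J. P. Bell, S. N. Burris and K. A. Yeats, \emph{Counting rooted trees: the universal law $t(n)\sim C\rho^{-n}n^{-3/2}$}, Electron. J. Combin. 13 (2006), R63.

\bibitem[Cay57]{Ca} A. Cayley, \emph{On the theory of the analytical forms called trees}, Philos. Mag. 13 (1857), 172--176.

\bibitem[DFM23]{DFM} L. Di Vizio, G. Fernandes and M. Mishna, \emph{Inhomogeneous order $1$ iterative functional equations with applications to combinatorics}, arXiv:2309.07680.

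\bibitem[DHR18]{DHR} T. Dreyfus, C. Hardouin and J. Roques, \emph{Hypertranscendence of solutions of Mahler equations}, J. Eur. Math. Soc. 20 (2018), 2209--2238.

\bibitem[DL84]{DL} J. Denef and L. Lipshitz, \emph{Power series solutions of algebraic differential equations}, Math. Ann. 267 (1984), 213--238.

\bibitem[FGS05]{FGS} P. Flajolet, S. Gerhold and B. Salvy, \emph{On the non-holonomic character of logarithms, powers, and the $n$th prime function}, Electron. J. Combin. 11(2) (2005), A2.

\bibitem[For81]{Fo} O. Forster, \emph{Lectures on Riemann surfaces}, Springer, 1981.

\bibitem[FS09]{FS} P. Flajolet and R. Sedgewick, \emph{Analytic combinatorics}, Cambridge University Press, 2009.

\bibitem[HRS75]{HRS} F. Harary, R. W. Robinson and A. J. Schwenk, \emph{Twenty-step algorithm for determining the asymptotic number of trees of various species}, J. Austral. Math. Soc. 20 (1975), 483--503.

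\bibitem[HS08]{HS} C. Hardouin and M. F. Singer, \emph{Differential Galois theory of linear difference equations}, Math. Ann. 342 (2008), 333--377.

\bibitem[Hur89]{Hu} A. Hurwitz, \emph{Sur le d\'eveloppement des fonctions satisfaisant \`a une \'equation diff\'erentielle alg\'ebrique}, Ann. Sci. \'Ecole Norm. Sup. (3) 6 (1889), 327--332.

\bibitem[MNS22]{MNS} A. Medvedev, K. D. Nguyen and T. Scanlon, \emph{Skew-invariant curves and the algebraic independence of Mahler functions}, arXiv:2203.05083.

\bibitem[Nis84]{Ni} K. Nishioka, \emph{A note on differentially algebraic solutions of first order linear difference equations}, Aequationes Math. 27 (1984), 32--48.

\bibitem[Ott48]{Ot} R. Otter, \emph{The number of trees}, Ann. of Math. 49 (1948), 583--599.

\bibitem[Pak18]{Pa} I. Pak, \emph{Complexity problems in enumerative combinatorics}, arXiv:1803.06636.

\bibitem[P\'ol37]{Po} G. P\'olya, \emph{Kombinatorische Anzahlbestimmungen f\"ur Gruppen, Graphen und chemische Verbindungen}, Acta Math. 68 (1937), 145--254.

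\bibitem[Ran92]{Ra} B. Rand\'e, \emph{\'Equations fonctionnelles de Mahler et applications aux suites $p$-r\'eguli\`eres}, thesis, Universit\'e Bordeaux I, 1992.

\bibitem[vdPS03]{vdPS} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.

\end{thebibliography}

\end{document}
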